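\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
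\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cm}{cm}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{The Ekedahl--Serre problem for Serre tuples of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex curve whose Jacobian is isogenous to the product of a Serre tuple of elliptic curves over $\Q$ has genus at most $16$. More generally, if a curve of genus at least $17$ has Jacobian isogenous to $E\times A$, and the Galois action on the torsion of the elliptic curve $E$ over the torsion field of $A$ has index at most $2$ in $\SL_2(\Zhat)$, then the curve is a double cover of a curve of genus $1$ or $2$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we bound the genus of the complex curves whose Jacobian is isogenous to a product of elliptic curves over $\Q$ with maximally independent torsion fields. The bound is $16$. It requires no assumption on the degree of the isogeny, on the field of definition of the curve, or on heights. As a consequence, we obtain explicit infinite sets of elliptic curves over $\Q$ in which no product of $17$ or more distinct members is isogenous to a Jacobian.

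Sections \ref{sub:problem} and \ref{sub:progress} recall the problem and what is known about it. Section \ref{sub:independent} defines the independence condition, and Section \ref{sub:main} states the results.

\subsection{The Ekedahl--Serre problem}\label{sub:problem}
An abelian variety is \textbf{completely decomposable} if it is isogenous to a product of elliptic curves. Ekedahl and Serre \cite{ES} found many curves with completely decomposable Jacobian, and asked the following.

\begin{question}[Ekedahl--Serre]\label{q:ES}
Is the genus of a complex curve with completely decomposable Jacobian bounded?
\end{question}

The question is difficult even when the elliptic factors are prescribed. The isogeny class of their product is dense in the moduli space of principally polarized abelian varieties, and each of its members has to be kept off the Torelli locus.

\subsection{Progress on the Ekedahl--Serre problem}\label{sub:progress}
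The largest example in \cite{ES} has genus $1297$. Many further genera were found by Paulhus and Rojas \cite{PR}, and Auffarth \cite{Auf} recently gave an example of genus $1777$.

In the other direction, Serre \cite{Ser97} showed that the genus is bounded when the curve and the isogeny are defined over a fixed finite field. Kukulies \cite{Kuk} used reduction modulo primes to treat certain families of curves. Chen, Lu, and Zuo \cite{CLZ} obtained bounds over number fields for factors satisfying Sato--Tate equidistribution. These arguments count points over residue fields, and so they need control of the field of definition.

Arbitrary isogenies appear in the related problem of Katz and Oort, which asks for an abelian variety over $\overline\Q$ that is isogenous to no Jacobian. Chai and Oort \cite{CO} and Tsimerman \cite{Tsi} solved it with CM abelian varieties. Masser and Zannier \cite{MZ} showed that in each fixed dimension $g\ge4$, most abelian varieties over $\overline\Q$ are examples, in a suitable sense. Our results are closest in spirit to theirs. Here, however, the examples are completely decomposable, and they are singled out by one condition on torsion that works in all large dimensions at once.

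\subsubsection*{Notation}
Fields are subfields of $\C$, and $\bar k$ is the algebraic closure of $k$ in $\C$. Curves are smooth, projective, and connected, and isogenies are taken over $\C$. For a curve $C$ of genus $g$ with canonical bundle $K$, we identify $J=\Jac C$ with $\operatorname{Pic}^{g-1}C$ and write line bundles additively. We let $\Theta=W_{g-1}$ be the theta divisor, $\theta$ its class, and $W=W^1_{g-1}$ its singular locus.

\subsection{Elliptic curves with independent torsion}\label{sub:independent}
Let $E$ be an elliptic curve and $A\ne0$ an abelian variety over $k$, and set $G_A=\Gal(\bar k/k(A_{\mathrm{tors}}))$. By the Weil pairing, $G_A$ fixes all roots of unity, so it acts on $E_{\mathrm{tors}}$ through a subgroup of $\SL_2(\Zhat)$. We denote the index of this subgroup by $m(E/A)$.

For elliptic curves $E_1,\dots,E_g$ over $\Q$, the Galois action on torsion takes values in the group of tuples in $\GL_2(\Zhat)^g$ with equal determinants. No $E_i$ has surjective Galois representation \cite[Proposition 22]{Ser72}, so the image has index at least $2^g$. When equality holds, $(E_1,\dots,E_g)$ is called a \textbf{Serre tuple} \cite{Jon,DHR}. The image then meets $\SL_2(\Zhat)^g$ in a product of subgroups of index $2$, and therefore
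\begin{equation}\label{eq:serre}
m\Big(E_i\Big/\prod_{j\ne i}E_j\Big)=2\qquad\text{for all } i.
\end{equation}
Jones \cite{Jon} proved that, for every $g$, almost all $g$-tuples are Serre tuples.

\subsection{Main results}\label{sub:main}
We answer Question \ref{q:ES} affirmatively for Serre tuples. Most of the argument needs only one of the factors to be independent of the rest.

\begin{thmx}\label{thm:main}
Let $C$ be a complex curve of genus $g$.
\begin{enumerate}
\item If $\Jac C$ is isogenous to $E_1\times\dots\times E_g$ for a Serre tuple $(E_1,\dots,E_g)$, then $g\le16$.
\item If $\Jac C$ is isogenous to $E_1\times\dots\times E_g$ for elliptic curves over a field $k$ whose joint Galois image contains $\SL_2(\Zhat)^g$, then $g\le7$.
\item Suppose that $\Jac C$ is isogenous to $E\times A$, where $E$ is an elliptic curve and $A$ is any abelian variety over a field $k$, and put $m=m(E/A)$. If $m=1$ and $g\ge8$, then $C$ is bielliptic. If $m=2$ and $g\ge17$, then $C$ is a double cover of a curve of genus $1$ or $2$.
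\end{enumerate}
\end{thmx}

Part (3) is proved in Section \ref{sub:three}, and parts (1) and (2) are deduced from it in Section \ref{sub:complete}. Daniels, Hatley, and Ricci \cite[Section 4]{DHR} showed that the curves in the next statement form Serre tuples, and that such a list of primes can be extended indefinitely.

\begin{coro}
Let $\ell_1,\dots,\ell_g\ge11$ be primes such that the integers $\ell_i(432\ell_i+1)$ are pairwise coprime. If $g\ge17$, then the product of the elliptic curves $y^2+xy=x^3+\ell_i$ is not isogenous to the Jacobian of a complex curve.
\end{coro}

\begin{remark}
Question \ref{q:ES} remains open in general. Our method says nothing when every factor is repeated, or when $m\ge3$. We do not claim that the constants $16$ and $7$ are optimal.
\end{remark}

\begin{remark}[Twisting the isogeny]
The Jacobian is obtained by gluing $E$ to $A$ along torsion points. Twisting the gluing by $G_A$ gives other Jacobians, and they all lie on one modular curve along which $A$ is constant. We show that this modular curve cannot contain so many Jacobians.

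The comparison of a Galois orbit with a degree is standard in this subject. What we need in addition is a degree bound that does not deteriorate with $g$, and we get it from the singularities of $\Theta$. The use of these singularities and of the heat equation is due to Andreotti and Mayer \cite{AM}. Our count is a relative of Mumford's computation of the class of their divisor \cite{Mum}, and of the work of Codogni and Kr\"amer on the specialization of conormal varieties \cite{CK}.
\end{remark}

\subsection{Organization}
Section \ref{sec:background} collects what we need about conormal varieties and curves. In Section \ref{sec:singular}, we compute the first Chern--Mather classes of $W$. Section \ref{sec:count} proves an inequality for families of divisors on a fixed abelian variety. In Section \ref{sec:family}, we construct the family to which it applies, and in Section \ref{sec:proof} we prove Theorem \ref{thm:main}.

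\section{Background}\label{sec:background}

We first recall Chern--Mather classes, and then the facts about curves that we use.

\begin{defn}
Let $X$ be an abelian variety, let $\PP_X$ be the space of lines in $H^0(X,\Omega^1_X)$, and let $h$ be its hyperplane class. The \textbf{conormal variety} $\Lambda_Y\subset X\times\PP_X$ of a reduced closed subscheme $Y\subsetneq X$ is the closure of the projectivized conormal bundle of the smooth locus of $Y$. It has pure dimension $\dim X-1$. The \textbf{Chern--Mather classes} of $Y$ are
\[
\cm_j(Y)=\pr_{X*}\big(h^{j-1}[\Lambda_Y]\big)\in H^{2j}(X,\Q).
\]
\end{defn}

If $Y$ is smooth of codimension $c$, then $\cm_j(Y)$ is the pushforward of $c_{j-c}(\Omega^1_Y)$. A class in $H^{2j}(X,\Q)$ is determined by its restriction to the complement of a closed set of codimension greater than $j$, so such a set may be ignored when computing $\cm_j$. These classes commute with pullback by isogenies, and also with general slices.

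\begin{lemma}\label{lem:slice}
Let $X=E\times A$ with $E$ an elliptic curve. For all but finitely many $z\in E$, the fiber $Y_z\subset A$ is reduced and $\cm_j(Y_z)=\cm_j(Y)|_A$.
\end{lemma}

\begin{proof}
Let $dz$ be the invariant differential of $E$. The tautological one-form vanishes on every subvariety of $\Lambda_Y$, so $z$ is constant on each component of $\Lambda_Y\cap(X\times\{[dz]\})$. For general $z$, linear projection from $[dz]$ is therefore a morphism on the fiber of $\Lambda_Y$ over $z$. It preserves $h$. By generic smoothness, this fiber and $Y_z$ are reduced, and the projection maps the fiber birationally onto $\Lambda_{Y_z}$.
\end{proof}

We use freely the theorems of Clifford, Martens, Mumford, and Castelnuovo, the uniform position theorem, the base point free pencil trick, and the connectedness of $W$. All of these are in \cite{ACGH}.

Near a point $L$ with $h^0(L)=2$, the divisor $\Theta$ is defined by the determinant of a $2\times2$ matrix of functions. The entries generate the ideal of $W$, and their differentials give the Petri map
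\[
H^0(L)\otimes H^0(K-L)\longrightarrow H^0(K).
\]
The tangent cone of $\Theta$ at $L$ is the quadric $Q_L=\det(s_it_j)$, where $s_i$ and $t_j$ are bases of the two factors. It has rank $4$ if the Petri map is injective, and rank $3$ otherwise.

If $C$ is hyperelliptic with pencil $M$, then $W=M+W_{g-3}$. Otherwise $W$ is Cohen--Macaulay of pure codimension $4$. If $C$ is trigonal with pencil $M$ and $g\ge5$, then $W$ has the two components $W^+=M+W_{g-4}$ and $W^-=K-W^+$ \cite{AM}.

On the symmetric product $C^{(b)}$, let $\eta$ be the class of $p+C^{(b-1)}$ and let $u$ be the Abel--Jacobi map. For a line bundle $P$ on $C$, let $P^{[b]}$ be the bundle with fiber $H^0(P|_D)$ at $D$. Then $K^{[b]}$ is the cotangent bundle, and \cite[Chapter VIII]{ACGH}
\begin{equation}\label{eq:chern}
c(P^{[b]})=(1-\eta)^{b-\deg P+g-1}e^{\theta/(1-\eta)},\qquad u_*\eta^i=\frac{\theta^{g-b+i}}{(g-b+i)!}.
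\end{equation}

The next lemma is well known; compare \cite{CK}.

\begin{lemma}\label{lem:Wd}
If $C$ is not hyperelliptic and $1\le c\le j\le g$, then $\cm_j(W_{g-c})=\binom{2j-2}{j-c}\theta^j/j!$. If $C$ is hyperelliptic and $3\le j\le g$, then $\cm_j(W_{g-3})=2^{j-3}\binom{j-1}{2}\theta^j/j!$.
\end{lemma}

\begin{proof}
In the first case, consider the pairs $(D,D')\in C^{(g-c)}\times|K|$ with $D\le D'$. They form the zero scheme of a section of $K^{[g-c]}\boxtimes\mathcal O(1)$. This scheme is finite over $|K|$, so it has the expected dimension. It is irreducible by uniform position, and it maps birationally onto $\Lambda_{W_{g-c}}$. Hence $\cm_j(W_{g-c})=u_*c_{j-c}(K^{[g-c]})$. By \eqref{eq:chern}, this is $\theta^j$ times a number that depends only on $c$ and $j$. When $g=j$, it counts the subdivisors of degree $j-c$ of a general canonical divisor, which gives the formula.

In the second case, let $p_D\in H^0((g-3)M)$ define the image of $D\in C^{(g-3)}$ in $\PP^1$. For general $D$ we have $H^0(K-D)=p_DH^0(2M)$. So the conormal variety is the birational image of $C^{(g-3)}\times\PP^2$, and $h$ pulls back to the sum of $2\eta$ and the hyperplane class of $\PP^2$. Now apply \eqref{eq:chern}.
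\end{proof}

In particular, for non-hyperelliptic $C$ we have $\cm_j(\Theta)=\gamma_j\theta^j$, where
\begin{equation}\label{eq:gamma}
(\gamma_1,\dots,\gamma_8)=\big(1,\ 1,\ 1,\ \tfrac56,\ \tfrac7{12},\ \tfrac7{20},\ \tfrac{11}{60},\ \tfrac{143}{1680}\big).
\end{equation}

We end this section with three deeper results.

\begin{theorem}[Green \cite{Gre}]\label{thm:green}
If $C$ is not hyperelliptic and $g\ge4$, then the tangent cones at the double points of $\Theta$ span the space of quadrics containing the canonical curve.
\end{theorem}

\begin{theorem}[Xiao \cite{Xia}]\label{thm:xiao}
For a non-isotrivial family of curves of genus $g\ge2$ over an algebraic curve, the constant part of the family of Jacobians has dimension at most $(5g+1)/6$.
\end{theorem}

\begin{theorem}[Ikeda \cite{Ike}, Naranjo--Ortega \cite{NO}]\label{thm:prym}
Among the double covers of curves of a given positive genus with a given number $r\ge6$ of branch points, a cover is determined by its polarized Prym variety.
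\end{theorem}

\section{The singular locus of the theta divisor}\label{sec:singular}

The main result of this section is Proposition \ref{prop:W}, which computes the first Chern--Mather classes of $W$. Since $C$ is not a general curve, we first have to locate the singularities of $W$.

\begin{lemma}\label{lem:bad}
Suppose that $C$ is neither hyperelliptic nor trigonal. Let $W^{\mathrm{bad}}\subset W$ be the locus where $h^0\ge3$ or the Petri map is not injective.
\begin{enumerate}
\item If $g\ge8$ and $C$ is not bielliptic, then $\dim W^{\mathrm{bad}}\le g-6$.
\item Suppose that $g\ge17$ and that $C$ is not a double cover of a curve of genus at most $2$. Then, outside a set of dimension at most $g-8$, every $L\in W^{\mathrm{bad}}$ has $L-M$ and $K-L-M$ effective for some pencil $M$ of degree $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of the Petri map contains no tensor of rank $1$. If it contains a tensor of rank $2$, then
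\begin{equation}\label{eq:rank2}
L=M+D_1,\qquad K-L=M+D_2,
\end{equation}
where $M$ carries a base point free pencil and $D_1,D_2$ are effective. Put $e=\deg M\ge4$, $b=g-1-e$, and $j=h^0(K-2M)\ge1$. We bound the dimension of the locus \eqref{eq:rank2} for fixed $e$ and $j$. The divisor $D_1+D_2\in|K-2M|$ determines $M$ and $L$ up to finitely many choices.

(1) Martens' theorem gives $\dim W^2_{g-1}\le g-6$, and all other points of $W^{\mathrm{bad}}$ satisfy \eqref{eq:rank2}. For $b=0$ there are finitely many. For $b\ge1$, Clifford's theorem gives $j\le b$ and Mumford's theorem gives $\dim W^1_e\le e-4$. So the dimension is at most $(e-4)+(b-1)=g-6$.

(2) Let $L$ be a general point of a component of $W^2_{g-1}$ of dimension at least $g-7$, and let $h^0(L)=r+1$. The tangent space of $W^r_{g-1}$ at $L$ is the annihilator of the image of the Petri map, so this map has rank at most $7$. The tensors of rank at most $2$ form a cone of dimension $4r\ge8$, which therefore meets the kernel nontrivially. So it again suffices to study \eqref{eq:rank2}.

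The variety $G^1_e$ of pencils has tangent space of dimension $2e-2-g+j$ at our pencil \cite[IV, Proposition 4.1]{ACGH}. Adding $j-1$, we see that $L$ moves in dimension at most $g-5-2(b-j)$. We may thus assume $j\ge b-1$. If $b\le4$, then $D_1+D_2$ moves in dimension at most $2b\le8$. If $b$ is $5$ or $6$, it moves in dimension at most $b+1$, by Martens' theorem. Both bounds are less than $g-8$.

It remains to exclude the range $5\le e\le g-8$. By Riemann--Roch, $h^0(2M)=j+e-b\ge e-1$. Let $\nu$ be the degree of the morphism given by $|2M|$. Its image has degree $2e/\nu$ and spans a space of dimension at least $e-2$. If $\nu\ge3$, then $e=6$, $\nu=3$, and $C$ is trigonal. If $\nu=2$, then the image has genus at most $2$, by the theorems of Clifford and Riemann--Roch. If $\nu=1$, then Castelnuovo's bound for curves of degree $2e$ in $\PP^{e-2}$ gives $g\le16$ for $e\le8$, and $g\le e+7$ for $e\ge9$. Each case is a contradiction.
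\end{proof}

We now describe the singularities of $W$ that come from a pencil of degree $3$ or $4$.

\begin{lemma}\label{lem:Z}
Suppose that $g\ge17$, that $C$ has gonality $e\in\{3,4\}$, and that $C$ is not a double cover of a curve of genus at most $2$. Then $C$ has a unique pencil $M$ of degree $e$. Put $P=K-2M$, $b=g-1-e$, and
\[
Z=\{M+D: D\in C^{(b)},\ h^0(P-D)>0\}.
\]
\begin{enumerate}
\item The variety $Z$ is irreducible of codimension $2e-1$ in $J$, and $h^0=2$ at its general point.
\item Near a general point of $Z$, the scheme $W$ is the hypersurface $\sum_{i=1}^{e-2}u_iv_i=0$ in a smooth germ of codimension $3$. Here the $u_i,v_i$ are part of a coordinate system, and they cut out $Z$.
\item If $e=4$, then $[Z]=\theta^7/840$. If $e=3$, then $\cm_5(Z)=\theta^5/60$ and $\cm_6(Z)=\theta^6/30$.
\end{enumerate}
\end{lemma}

\begin{proof}
Uniqueness follows from the Castelnuovo--Severi inequality. We claim that $h^0(2M)=3$, so that $h^0(P)=g+2-2e$, and that $|P|$ is base point free and birational.

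If $e=3$, then the canonical curve lies on a scroll of type $(\alpha_1,\alpha_2)$ with $\alpha_i\ge(g-4)/3>3$, and
\begin{equation}\label{eq:maroni}
H^0(K-iM)=\Sym^{\alpha_1-i}H^0(M)\oplus\Sym^{\alpha_2-i}H^0(M)\qquad(i=0,1,2),
\end{equation}
compatibly with multiplication; see \cite{MS}. This gives the claim, and shows that $P$ is very ample.

If $e=4$ and $h^0(2M+p)\ge4$ for some point $p$, then $C$ has a base point free $g^3_8$ or $g^3_9$ whose morphism has degree dividing $4$. This forces $g\le12$, or makes $C$ a double cover of a curve of genus at most $1$. So $h^0(2M)=3$ and $|P|$ has no base points. Since $|P|$ is a $g^{g-7}_{2g-10}$, it is birational unless it is a double cover of a curve of genus at most $2$. This proves the claim.

(1) Let $\Delta\subset C^{(b)}$ be the scheme where $H^0(P)\otimes\mathcal O\to P^{[b]}$ is not injective. Let $\widetilde\Delta\subset C^{(b)}\times|P|$ be the scheme of pairs $(D,D')$ with $D\le D'$. It is finite over $|P|$, so each of its components dominates $|P|$, and it is irreducible by uniform position. A general $D'\in|P|$ imposes $h^0(K-M)-h^0(M)=b$ conditions on $|K-M|$. Some subdivisor of degree $b$ imposes as many, and by irreducibility all of them do. So $h^0(M+D)=2$ for general $D\in\Delta$, and consequently $h^0(D)=h^0(P-D)=1$. Thus $\widetilde\Delta\to\Delta\to Z$ are birational, which gives (1). Moreover, $\Delta$ is generically smooth, because $\widetilde\Delta$ is \'etale over the reduced members of $|P|$.

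(2) At a general point of $Z$ the Petri map has rank $3$. So $W$ is a hypersurface $f=0$ in a smooth germ of codimension $3$. It contains $M+W_b$, which is locally isomorphic to $C^{(b)}$ and is cut out by coordinates $u_1,\dots,u_{e-2}$. Write $f=\sum u_iv_i$. On $M+W_b$, the $v_i$ define the scheme where the Petri map is not injective. The pencil trick identifies the kernel of that map with $H^0(P-D)$, compatibly with base change, so this scheme is $\Delta$. As $\Delta$ is smooth of codimension $e-2$ at our point, the $u_i,v_i$ are part of a coordinate system.

(3) By Porteous' formula, $[\Delta]=c_{e-2}(P^{[b]})$. By \eqref{eq:chern}, this equals $\theta-3\eta$ for $e=3$ and $6\eta^2-3\eta\theta+\theta^2/2$ for $e=4$. The pushforwards are $\theta^5/60$ and $\theta^7/840$.

Finally, let $e=3$. Since $P$ is very ample, outside codimension $2$ a member of $|P|$ is reduced except for at most one double point. There $|P|$ meets the diagonal of $C^{(2b)}$ transversally, because it has no base points. So $\widetilde\Delta$ is smooth in codimension $1$. The map $\widetilde\Delta\to J$ is an embedding except where $h^0(D)\ge2$ or $h^0(P-D)\ge2$. By Martens' theorem for $W^1_{g-4}$, this exceptional set has image of dimension at most $g-7$. Hence, away from codimension $7$ in $J$, the variety $Z$ is a smooth divisor of class $\theta-3\eta$ in $C^{(g-4)}$. The canonical class of $C^{(g-4)}$ is $\theta+3\eta$, so adjunction gives $\cm_6(Z)=2\theta\,[Z]$.
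\end{proof}

\begin{prop}\label{prop:W}
Under the hypotheses of Lemma \ref{lem:bad}(1), the variety $W$ is irreducible, the quadric $Q_L$ has rank $4$ for general $L\in W$, and
\[
\cm_4(W)=\tfrac1{12}\theta^4,\qquad \cm_5(W)=\tfrac16\theta^5.
\]
Under the hypotheses of Lemma \ref{lem:bad}(2), we also have $\cm_6(W)=\frac15\theta^6$, and
\[
\cm_7(W)=\begin{cases}\big(\tfrac{11}{60}-\tfrac1{420}\big)\theta^7&\text{if $C$ is tetragonal},\\[2pt] \tfrac{11}{60}\theta^7&\text{otherwise}.\end{cases}
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:bad}(1), $W$ is smooth in codimension $1$. It is also Cohen--Macaulay and connected, so it is normal and irreducible.

We remove from $J$ a closed set of codimension at least $6$ in the first case, and at least $8$ in the second. We may then assume that $h^0=2$ on $W$, and that the Petri map is injective except, for tetragonal $C$ in the second case, at general points of $Z$.

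Now $W$ is a local complete intersection. Let $\Pi$ be the bundle of lines in its conormal bundle, which has fiber $H^0(L)\otimes H^0(K-L)$, and let $h'$ be the hyperplane class of $\Pi$. The equation of $\Theta$ gives a nondegenerate quadratic form on the normal bundle with values in $\mathcal O(\Theta)$. The dual form cuts out the divisor $\Sigma\subset\Pi$ of rank one tensors, so $[\Sigma]=2h'-\theta$.

The variety $\Lambda_\Theta$ is the blow-up of $\Theta$ in its Jacobian ideal, and its exceptional divisor has class $\theta-h$. This divisor is reduced over the points where $Q_L$ has rank $4$. By the proof of Lemma \ref{lem:Wd}, its fiber over any $L\in W$ is the image of $|L|\times|K-L|$. So the Petri map is a morphism on $\Sigma$, pulls $h$ back to $h'$, and pushes $[\Sigma]$ forward to the exceptional divisor. We multiply by $h^{j-2}$ and push forward to $J$. Writing $w_j$ for the pushforward of $h'^{\,j-1}$ from $\Pi$, we obtain
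\[
2w_j-\theta w_{j-1}=(\gamma_{j-1}-\gamma_j)\theta^j.
\]
Since $w_3=0$, the values \eqref{eq:gamma} give $w_j/\theta^j=\frac1{12},\frac16,\frac15,\frac{11}{60}$ for $j=4,5,6,7$.

Where the Petri map is injective, it identifies $\Pi$ with $\Lambda_W$. This proves everything except the value of $\cm_7(W)$ for tetragonal $C$. In that case, Lemma \ref{lem:Z}(2) shows that the base scheme of $\Pi\dashrightarrow\Lambda_W$ is a reduced copy of $Z$. It has codimension $6$ in $\Pi$, and $\Pi$ has multiplicity $2$ along it. Blowing it up gives $\cm_7(W)=w_7-2[Z]$, and we conclude by Lemma \ref{lem:Z}(3).
\end{proof}

For trigonal curves we need one more fact.

\begin{lemma}\label{lem:trig}
Let $C$ be trigonal with $g\ge8$. Then $Q_L$ has rank $4$ at a general point of $W^\pm$. If $g\ge17$, and $v\in H^0(K)^*$ satisfies $Q_L(v)=0$ for general $L\in Z$, then $Q_L(v)=0$ for general $L\in W^\pm$.
\end{lemma}

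\begin{proof}
Since $Q_L=Q_{K-L}$, it suffices to treat $W^+$. Clifford's theorem gives $h^0(2M)=3$, so $h^0(K-2M)=g-4$. For general $D\in C^{(g-4)}$ we therefore have $h^0(M+D)=2$ and $h^0(K-2M-D)=0$, which is the first claim.

For $p\in H^0(P)$, consider the quadratic form $s\mapsto v(ps^2)$ on $H^0(M)$. If $L\in Z$ comes from a general $p$, then $Q_L(v)$ is the discriminant of this form. So all these binary forms are degenerate. They form a vector space, which must have dimension at most $1$, and hence some $s_0\ne0$ lies in the kernel of all of them. By \eqref{eq:maroni}, $v$ then vanishes on $s_0H^0(M)H^0(P)=s_0H^0(K-M)$. Thus the matrix $(v(s_it_j))$ has a zero row for general $L\in W^+$.
\end{proof}

\section{Singular members of a family of divisors}\label{sec:count}

The goal of this section is Proposition \ref{prop:count}, which limits the number of very singular members in a family of divisors of small degree.

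Let $A$ be an abelian variety of dimension $n$, and let $\cL$ be an ample line bundle on $A$ with class $\ell$. Let $B$ be a curve, and let $B\to|\cL|$, $y\mapsto D_y$, be a morphism under which $\mathcal O(1)$ pulls back to a bundle of degree $\delta$. Assume that some $D_y$ is reduced, and let $\cD\subset A\times B$ be the total space.

The derivatives of an equation of $\cD$ along $A$ generate the \textbf{relative Jacobian ideal} on $\cD$. Its blow-up $\Lambda$ lies in $A\times B\times\PP_A$. Let $R$ be the cycle of the exceptional divisor, and let $R_y$ be the part of $R$ supported over $y$. For a cycle $\Gamma$ of dimension $n-1$ on $A\times B\times\PP_A$, put $\deg_j\Gamma=(\ell^{n-j}h^{j-1}\cdot\Gamma)/\ell^n$. For $1\le\kappa\le n$ and $D_y$ reduced, define
\[
V_\kappa(y)=\sum_{j=1}^\kappa\deg_jR_y,\qquad T_\kappa(y)=\sum_{j=1}^\kappa\deg_j\Lambda_{D_y}.
\]
The classes $\ell$ and $h$ are nef, so $\deg_j$ is nonnegative on effective cycles. As $\ell-h$ is effective on $\Lambda_{D_y}$, we have $\deg_j\Lambda_{D_y}\le\deg_1\Lambda_{D_y}=1$, and so $T_\kappa(y)\le\kappa$.

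\begin{lemma}\label{lem:hensel}
If $D_y$ is reduced, then the fiber of $\Lambda$ over $y$ satisfies $[\Lambda_y]\le[\Lambda_{D_y}]+2R_y$.
\end{lemma}

\begin{proof}
Let $t$ be a parameter at $y$, and let $f(x,t)$ be a local equation of $\cD$. Let $\Gamma$ be a prime divisor over $y$ on the normalization of $\Lambda$. Let $\alpha$ and $\beta$ be the orders along $\Gamma$ of $t$ and of the relative Jacobian ideal. The divisors with $\beta=0$ meet the locus where $\cD\to B$ is smooth, and together they contribute $[\Lambda_{D_y}]$. So we must show that $\alpha\le2\beta$ when $\beta>0$.

Suppose that $\alpha>2\beta$. Take an arc transverse to $\Gamma$ at a general point, with image $(x(s),t(s))$ in $\cD$. Then $f(x(s),0)$ has order at least $\alpha$, and $\nabla_xf(x(s),0)$ has order $\beta$. Hensel's lemma gives an arc $x'(s)$ in $D_y$ that is congruent to $x(s)$ modulo $s^{\alpha-\beta}$. Since $\alpha-\beta>\beta$, the gradients along the two arcs have the same leading term. So $\Gamma$ maps into $\Lambda_{D_y}$, and by dimension it maps onto a component. This forces $\beta=0$.
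\end{proof}

\begin{prop}\label{prop:count}
Let $S\subset B$ be a nonempty finite set such that $D_y$ is reduced for all $y\in S$, and let $1\le\kappa\le n$. Then some $y\in S$ satisfies
\[
|S|\,V_\kappa(y)\le\delta\,\big(1+T_\kappa(y)+2V_\kappa(y)\big).
\]
\end{prop}

\begin{proof}
Choose $y\in S$ with $V_\kappa(y)$ minimal. On $\Lambda$ we have $h\equiv\ell+\delta[\Lambda_y]-R$ numerically. Put $a_j=(\ell^{n-j}h^j\cdot\Lambda)/\ell^n$. Then $a_0=\delta$, $a_\kappa\ge0$, and
\[
a_j-a_{j-1}=\delta\deg_j[\Lambda_y]-\deg_jR.
\]
Summing over $j$ gives
\[
|S|\,V_\kappa(y)\le\sum_{j=1}^\kappa\deg_jR\le\delta\Big(1+\sum_{j=1}^\kappa\deg_j[\Lambda_y]\Big).
\]
Now apply Lemma \ref{lem:hensel}.
\end{proof}

We will bound $R_y$ from below with two local models. In both, $t$ is a parameter at $y$, and the other variables are part of a system of analytic coordinates on $A\times B$ relative to $B$.

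\begin{lemma}\label{lem:local}
Let $Y\subset D_y$ be an irreducible subvariety.
\begin{enumerate}
\item If near a general point of $Y$ the divisor $\cD$ is $x_1^2+\dots+x_c^2+t^a=0$, with $c\ge3$ and $Y=\{x=t=0\}$, then $\Lambda_Y$ has multiplicity $a$ in $R_y$.
\item If near a general point of $Y$ the divisor $\cD$ is $x_1^2+x_2^2+x_3^2+u^2v^2+t=0$, with $Y=\{x=u=v=t=0\}$, then $\Lambda_Y$ has multiplicity $3$ in $R_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the ideal is $(x_1,\dots,x_c)$, and the exceptional divisor is $Y\times\PP^{c-1}\times\{t^a=0\}$. In (2) the ideal is $(x_1,x_2,x_3,uv^2,u^2v)$. On a slice transverse to $Y$, the points with a fixed general conormal direction form the smooth curve $u=\lambda_1s$, $v=\lambda_2s$, $x_i=\mu_is^3$, for suitable nonzero constants. The ideal has order $3$ on this curve.
\end{proof}

\section{The family of twists}\label{sec:family}

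Let $C$, $E$, $A$, $k$, and $m$ be as in Theorem \ref{thm:main}(3), and \emph{suppose that the conclusion fails}. In this section, we place the Galois twists of $J$ in a family over a modular curve. The main result is Proposition \ref{prop:smoothing}, which says that $W$ is smoothed in this family.

Since $m$ is finite, $E$ has no complex multiplication and $\operatorname{Hom}(E,A)=0$. Let $\psi\colon E\times A\to J$ be an isogeny, with kernel $\cK$. Then $\psi^*\mathcal O(\Theta)=\cL_E\boxtimes\cL$, where $\cL$ is ample on $A$ and $\cL_E$ has some degree $d>0$. The polarized variety $J$ is defined over $\bar k$, and by Torelli's theorem so is $C$. The group $G_A$ fixes the torsion of $A$ and of its dual, so it fixes the class of $\cL$. Hence
\begin{equation}\label{eq:twist}
\Jac({}^\sigma C)\cong(E\times A)/(\sigma\times1)\cK\qquad(\sigma\in G_A),
\end{equation}
with the polarization that descends from $\cL_E\boxtimes\cL$.

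Write $E_\tau=\C/(\Z+\Z\tau)$ and $E=E_{\tau_0}$. For $r\in\Z/d\Z$, put
\[
\theta_r(z,\tau)=\sum_{\nu\in r/d+\Z}\exp(\pi id\nu^2\tau+2\pi id\nu z).
\]
After a translation, $\psi^*\Theta$ is defined by $\sum_r\theta_r(z,\tau_0)s_r(x)$ for certain $s_r\in H^0(A,\cL)$. Define
\[
\vartheta(z,x,\tau)=\sum_r\theta_r(z,\tau)s_r(x).
\]
The basis $1/d,\tau/d$ of $E_\tau[d]$ transports $\cK\subset E[d]\times A$ to a subgroup $\cK_\tau\subset E_\tau\times A$. The theta group acts on the $\theta_r$ by matrices that do not depend on $\tau$. So, for every $\tau$, the divisor $\vartheta=0$ descends to a theta divisor on the principally polarized variety
\[
J_\tau=(E_\tau\times A)/\cK_\tau.
\]
For sufficiently divisible $N$, this family of divisors is algebraic over the modular curve $Y(N)$. Let $\mu$ be the degree of $X(N)\to X(1)$. We call a point $\tau\in\SL_2(\Z)\tau_0$, or its image in $X(N)$, \textbf{special} if $J_\tau\cong\Jac({}^\sigma C)$ for some $\sigma\in G_A$.

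\begin{lemma}\label{lem:orbit}
The curve $X(N)$ has at least $\mu/m$ special points.
\end{lemma}

\begin{proof}
Since $j(E)\ne0,1728$, there are $\mu$ points above $j(E)$. They correspond to the classes $\pm\gamma$ with $\gamma\in\SL(E[N])$, and the fiber over such a point is $(E\times A)/(\gamma\times1)\cK$. By \eqref{eq:twist}, the point is special whenever $\gamma$ lies in the image of $G_A$.
\end{proof}

Fix a special point $\tau_1$, and put $t=\tau-\tau_1$. The curves ${}^\sigma C$ satisfy the same geometric hypotheses as $C$, so we keep the letters $C$, $J$, $\Theta$, $W$ for the objects at $\tau_1$.

Let $Y$ be a component of $W$, and let $c$ be its codimension. For general $L\in Y$, the quadric $Q_L$ has rank $c$. This follows from Proposition \ref{prop:W} and Lemma \ref{lem:trig}, and in the hyperelliptic case from the formula for $Q_L$ in the next proof. By the Morse lemma with parameters, near such a point Riemann's theta function has the form
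\[
x_1^2+\dots+x_c^2+\varphi(w,\Omega).
\]
Here $w$ is a system of coordinates along $Y$, and $\Omega$ is a period matrix close to the period matrix $\Omega_1$ of $J$. We have $\varphi(w,\Omega_1)=0$. By the heat equation, the differential of $\varphi(w,\cdot)$ at $\Omega_1$ is a nonzero multiple of the tangent quadric at $w$.

Let $a(Y)\in\{1,2,\dots,\infty\}$ be the order in $t$ of the restriction of $\varphi$ to our family. If $a(Y)$ is finite, then the family of theta divisors has the local equation
\begin{equation}\label{eq:model1}
x_1^2+\dots+x_c^2+t^{a(Y)}=0.
\end{equation}
The family is algebraic and the Morse lemma holds \'etale locally, so this is valid on a dense Zariski open subset of $Y$.

\begin{prop}\label{prop:smoothing}
For every component $Y$ of $W$, the order $a(Y)$ is finite.
\end{prop}

\begin{proof}
Either $W$ is irreducible, or its two components are exchanged by the symmetry of the theta divisors. So if the claim fails, then it fails for every component.

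Suppose that $C$ is not hyperelliptic. The period matrices of nearby curves form a smooth germ $\mathcal T$, whose conormal space at $\Omega_1$ is the space $I_2$ of quadrics containing the canonical curve. A general point of $W$ is a smooth point of the expected dimension, so it deforms with the curve. Hence every function $\varphi(w,\cdot)$ vanishes on $\mathcal T$. The tangent quadrics along an open subset of $Y$ have the same span as those along all of $Y$. By Theorem \ref{thm:green}, the differentials of the functions $\varphi(w,\cdot)$ therefore span $I_2$, and these functions cut out $\mathcal T$.

If $C$ is hyperelliptic, let $\mathcal T$ be the germ of the hyperelliptic locus, which is smooth of codimension $\binom{g-1}2$. The functions $\varphi(w,\cdot)$ again vanish on $\mathcal T$. The tangent quadrics are $(ps_0^2)(ps_1^2)-(ps_0s_1)^2$, where $s_0,s_1$ is a basis of $H^0(M)$ and $p\in H^0((g-3)M)$ is general. In the monomial basis $X_0,\dots,X_{g-1}$ of $H^0(K)$, their span contains the $\binom{g-1}2$ independent quadrics
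\[
X_iX_{j+2}+X_{i+2}X_j-2X_{i+1}X_{j+1}\qquad(0\le i\le j\le g-3).
\]
So these functions cut out $\mathcal T$ in this case as well.

Thus $J_\tau$ is a Jacobian for all $\tau$ near $\tau_1$, and hence at the generic point of $Y(N)$. After a finite base change, we get a family of curves of genus $g$ whose Jacobians are isogenous to $E_\tau\times A$. It is not isotrivial, and its constant part has dimension $g-1$. Theorem \ref{thm:xiao} gives $g\le7$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Suppose that $C$ is trigonal and $g\ge17$. Then either $a(W^\pm)\ge2$, or near a general point of $Z$ the family of theta divisors has the local equation
\begin{equation}\label{eq:model2}
x_1^2+x_2^2+x_3^2+u^2v^2+t=0.
\end{equation}
\end{lemma}

\begin{proof}
We have $4\pi id\,\partial_\tau\vartheta=\partial_z^2\vartheta$. So $\partial_\tau\vartheta$ vanishes at a double point $L$ exactly when $Q_L(\partial_z)=0$. If this happens for general $L\in Z$, then $a(W^\pm)\ge2$ by Lemma \ref{lem:trig}.

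Otherwise, near a general point $L\in Z$, the family is given by $t+f_0=0$, where $f_0$ is an equation of $\Theta$. The kernel of the Petri map is spanned by a tensor of rank $2$. So we may write $f_0=y_1^2+y_2^2+y_3^2+f^2$, where $y_1,y_2,y_3,f$ generate the ideal of $W$, the $y_i$ are part of a coordinate system, and $df=0$ at $L$. By Lemma \ref{lem:Z}(2), we can choose the remaining coordinates so that $f|_{y=0}=uv$.

Now apply the Morse lemma in the variables $y_i$. At the critical point we have $y_i=-f\,\partial f/\partial y_i$. So $f$ is a unit times $uv$ there, and the critical value is a unit times $u^2v^2$. Absorbing the unit into $u$ gives \eqref{eq:model2}.
\end{proof}

\section{Proving the genus bounds}\label{sec:proof}

We now restrict the family of theta divisors to translates of $A$, and compare Lemma \ref{lem:orbit} with Proposition \ref{prop:count}.

\subsection{Proof of Theorem \ref{thm:main}(3)}\label{sub:three}
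We keep the assumptions of Section \ref{sec:family}. At a special point $\tau_1$, consider the preimages in $E_{\tau_1}\times A$ of $\Theta$, of the components of $W$, and of $Z$ when \eqref{eq:model2} holds. Call $z\in E_{\tau_1}$ \textbf{good} if two conditions hold. First, Lemma \ref{lem:slice} applies at $z$ to all these preimages. Second, for each of them other than that of $\Theta$, the intersection with $\{z\}\times A$ is transverse at the general point of each of its components, and \eqref{eq:model1} or \eqref{eq:model2} is valid there.

All but finitely many $z$ are good. Moreover, there are only finitely many special points modulo a fixed congruence subgroup. So we can choose $\alpha,\beta\in\Q$, of large order modulo $\Z^2$, such that $\alpha\tau_1+\beta$ is good at every special point $\tau_1$.

Up to a common factor without zeros, the functions $\theta_r(\alpha\tau+\beta,\tau)$ are theta constants with rational characteristics. For $N$ sufficiently divisible, they are holomorphic modular forms of weight $1/2$ for $\Gamma(N)$ with a common multiplier. Such a form has $\mu/24$ zeros on $X(N)$. Hence $\vartheta(\alpha\tau+\beta,x,\tau)$ defines a morphism
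\[
B=X(N)\longrightarrow|\cL|\qquad\text{with}\qquad\delta\le\mu/24.
\]
Let $S\subset B$ be the set of special points. By Lemma \ref{lem:orbit} and Proposition \ref{prop:count}, for each $\kappa\le g-1$ there is a point $y\in S$ with
\begin{equation}\label{eq:final}
\Big(\frac{24}m-2\Big)V_\kappa(y)\le1+T_\kappa(y).
\end{equation}

By transversality, the slices $z=\alpha\tau+\beta$ inherit the local equations \eqref{eq:model1} and \eqref{eq:model2}. So Proposition \ref{prop:smoothing} and Lemma \ref{lem:local} show that $R_y$ contains the conormal variety of the slice of each component $Y$ of $W$, with multiplicity $a(Y)\ge1$. When \eqref{eq:model2} holds, $R_y$ also contains that of $Z$, with multiplicity $3$. By Lemma \ref{lem:slice}, if $\cm_j(Y)=c\,\theta^j$, then $\deg_j$ takes the value $c$ on the conormal variety of the slice of $Y$. In particular, $T_\kappa(y)=\gamma_1+\dots+\gamma_\kappa$ when $C$ is not hyperelliptic. There are three cases.

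\begin{enumerate}
\item \underline{$C$ is hyperelliptic}. Lemma \ref{lem:Wd} gives $V_5\ge\frac16+\frac14+\frac15$, and we know that $T_5\le5$.

\item \underline{$C$ is trigonal}. By Lemma \ref{lem:Wd}, each of $W^\pm$ contributes
\[
\tfrac1{24},\quad\tfrac8{120},\quad\tfrac{45}{720},\quad\tfrac{220}{5040},\quad\tfrac{1001}{40320}
\]
for $j=4,\dots,8$. The first three terms give $V_6\ge\frac{41}{120}$. The five terms add up to more than $0.239$. If $m=2$, then Lemmas \ref{lem:dichotomy} and \ref{lem:Z}(3) give
\[
V_8\ge\min\Big\{4\cdot0.239,\ \ 2\cdot0.239+3\big(\tfrac1{60}+\tfrac1{30}\big)\Big\}=0.628.
\]

\item \underline{$C$ is neither}. Proposition \ref{prop:W} gives $V_5\ge\frac1{12}+\frac16$. If $m=2$, it also gives $V_7\ge\frac1{12}+\frac16+\frac15+\frac{11}{60}-\frac1{420}$.
\end{enumerate}

Table \ref{table} collects these bounds. Every row contradicts \eqref{eq:final}, and this proves Theorem \ref{thm:main}(3).\qed

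\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|c|c|c|c|}
\hline
$m$ & Type of $C$ & $\kappa$ & $V_\kappa\ge$ & $(24/m-2)V_\kappa\ge$ & $1+T_\kappa\le$\\ \hline\hline
$1$ & hyperelliptic & $5$ & $37/60$ & $13.56$ & $6$\\
$1$ & trigonal & $6$ & $41/120$ & $7.51$ & $5.77$\\
$1$ & other & $5$ & $1/4$ & $5.50$ & $5.42$\\ \hline
$2$ & hyperelliptic & $5$ & $37/60$ & $6.16$ & $6$\\
$2$ & trigonal & $8$ & $0.628$ & $6.28$ & $6.04$\\
$2$ & other & $7$ & $53/84$ & $6.30$ & $5.95$\\ \hline
\end{tabular}
\medskip
\caption{The two sides of \eqref{eq:final}}\label{table}
\end{table}

\subsection{Completing the proof of Theorem \ref{thm:main}}\label{sub:complete}
Suppose that part (1) or part (2) fails. By \eqref{eq:serre} and part (3), there is a double cover $C\to C'$ with $C'$ of genus $1$ or $2$. It has at least $6$ branch points. The $E_i$ are pairwise non-isogenous and have no complex multiplication, so every abelian subvariety of $J$ is the image of a subproduct. Renumber the factors so that $E_1$ is a factor of $\Jac C'$, and put $A=E_2\times\dots\times E_g$. The Prym variety of the cover is then the image of a subproduct of $A$. So, together with its polarization, it is fixed by $G_A$. Theorem \ref{thm:prym} gives ${}^\sigma C\cong C$ for all $\sigma\in G_A$.

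Let $U_i$ be the rational adelic Tate module of $E_i$, and let $T\subset U_1\oplus\dots\oplus U_g$ be the adelic Tate module of $J$. The group $G_A$ acts trivially on $U_2,\dots,U_g$, and it acts on $U_1$ through a subgroup $H\subset\SL_2(\Zhat)$ of index at most $2$. A polarized isomorphism $J\to{}^\sigma J$ is given by an element of $\operatorname{End}(\prod E_i)\otimes\Q=\Q^g$ that preserves the polarization, that is, by some $\epsilon\in\{\pm1\}^g$. Thus $\sigma T=\epsilon T$, and $\sigma^2T=T$.

It follows that the squares in $H$ act trivially on the finite group $F=\pr_1(T)/(T\cap U_1)$. An element $\gamma\in\SL_2(\Z)$ of order $3$ is a square in $H$ and satisfies $1+\gamma+\gamma^2=0$, so $3F=0$. The factor $\SL_2(\Z_3)$ has no subgroup of index $2$, so it lies in $H$. Its element $-1$ is a square, and this gives $2F=0$. Hence $F=0$.

So $T\cap U_1$ is an orthogonal direct summand of $T$, and $J$ is a product of principally polarized abelian varieties. This contradicts the irreducibility of $\Theta$.\qed

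\end{document}
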